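\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title[Zakharov--Kuznetsov equation on a generic layer]
{Large-time behavior of large solutions to the three-dimensional Zakharov--Kuznetsov equation on a generic layer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The three-dimensional Zakharov--Kuznetsov equation is considered on a layer $\R\times\Omega$ with the Dirichlet boundary condition, for finite energy data of arbitrary size and a Baire generic smooth cross-section $\Omega$. Along every path faster than the linear waves, every solution approaches locally the set of solitary waves, outside a set of times of density zero. Non-dispersive solutions moving along such paths are solitary waves. Every solution either decays ahead of the linear waves or develops a solitary wave at its front. This gives the exact mass threshold for large-time decay. Asymptotic stability of the set of ground states of any mass is also proved.
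\end{abstract}

\maketitle

\section{Introduction. Description of main results}\label{S1}

The Zakharov--Kuznetsov equation (ZK)
\begin{equation}\label{1.1}
u_t+bu_x+\Delta u_x+uu_x=0,
\end{equation}
where $u=u(t,x,y)$, $y\in\R^2$, $\Delta=\partial_x^2+\Delta_y$ and $b\in\R$, models ion-acoustic waves in a magnetized plasma \cite{ZK,LLS}. We study it on a layer $\Sigma=\R\times\Omega$, where $\Omega\subset\R^2$ is a bounded domain of class $C^3$, under the conditions
\begin{equation}\label{1.2}
u\big|_{t=0}=u_0,\qquad u\big|_{\partial\Sigma}=0.
\end{equation}
Our aim is to describe solutions as $t\to+\infty$ without any smallness assumption.

For this problem Faminskii \cite{F15} constructed global weak solutions and proved their uniqueness in weighted subspaces of $H_0^1$. He also showed that there are solutions decaying exponentially in a norm with weight $e^{\alpha x}$, provided that $\|u_0\|_{L_2}$ is small and, for $b>0$, that $\Omega$ is small. The dissipative effect of the Dirichlet condition behind this result goes back to \cite{LT}. For related boundary value problems see \cite{LP,F24}. The problem in $\R^3$ is globally well-posed in $L_2$ and in $H^1$ \cite{HK}.

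Large solutions need not decay, because \eqref{1.1} has solitary waves. The soliton resolution conjecture suggests that these are the only obstruction. For the Korteweg--de Vries equation (KdV) statements of this kind come from inverse scattering \cite{ES}, which is not available for ZK. Martel and Merle \cite{MM} reduced asymptotic stability for generalized KdV equations to a Liouville theorem: a non-dispersive solution \emph{close to a soliton} is a soliton. This scheme was carried out for ZK near solitons in $\R^2$ and $\R^3$ \cite{CMPS,FHRY,PV}, and near line solitons on $\R\times\mathbb T$ \cite{Y}. It rests on spectral properties of the linearized operator. For large solutions in $\R^2$ and $\R^3$, decay along a sequence of times was proved in \cite{MMPP}, in regions that contain no solitons. We know of no earlier description of large solutions to \eqref{1.1}, \eqref{1.2}.

Let $L_p=L_p(\Sigma)$, $H_0^1=H_0^1(\Sigma)$, $\|\cdot\|=\|\cdot\|_{L_2}$ and $\Sigma_R=(-R,R)\times\Omega$. Integrals written without a domain and a differential are taken over $\Sigma$, and the argument $y$ is often omitted. Let $\lambda_1<\lambda_2\le\dots$ and $\psi_l$ be the eigenvalues and orthonormal eigenfunctions of $-\Delta_y$ in $H_0^1(\Omega)$. The group velocities of linear waves are $b-3\xi^2-\lambda_l$, and the largest of them is
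$$
c_0=b-\lambda_1 .
$$
The \emph{mass} of $\varphi\in H_0^1$ is $\|\varphi\|^2$, and its \emph{energy} is
$$
E(\varphi)=\int\Bigl(\frac12|\nabla\varphi|^2-\frac{\lambda_1}2\varphi^2-\frac16\varphi^3\Bigr).
$$

\begin{definition}\label{D1.1}
A \emph{solution} on an interval $I$ is a real function $u\in L_\infty(I;H_0^1)$ satisfying \eqref{1.1} in the sense of distributions. It is \emph{global} if $I=[0,+\infty)$ and \emph{entire} if $I=\R$. A Lipschitz function $\gamma(t)$ is a \emph{fast path} if $\operatorname{ess\,inf}\gamma'>c_0$.
\end{definition}

A global solution with $E(u(t))\le E(u_0)$ exists for each $u_0\in H_0^1$ (Lemma~\ref{L2.2}). We make no use of uniqueness. The \emph{solitary waves} are the solutions $Q(x-ct,y)$, where $Q$ belongs to
$$
\cS_c=\{Q\in H_0^1:\ \Delta Q+(b-c)Q+Q^2/2=0\}.
$$
This set contains $0$ and is invariant under translations in $x$.

Fix a bounded domain $\Omega_0\subset\R^2$ of class $C^\infty$ and $k\in\{3,4,\dots,\infty\}$. The $C^k$ embeddings $h:\overline\Omega_0\to\R^2$ form an open subset $\mathcal O^k$ of $C^k(\overline\Omega_0;\R^2)$. As in \cite{He}, a statement holds for \emph{generic} $\Omega$ if it holds for $\Omega=h(\Omega_0)$ with $h$ in a dense $G_\delta$ subset of $\mathcal O^k$. One such subset serves for all the results below and all $b$.

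\begin{theorem}\label{T1.1}
Let $\Omega$ be generic. Let $u$ be any global solution and $\gamma$ a path with $c_0<c_1\le\gamma'\le c_2$. Let $\mathcal K$ be the set of all $Q\in\cS_c$ with $c_1\le c\le c_2$ and $\|Q\|_{H^1}\le\sup_t\|u(t)\|_{H^1}$. Then for every $R>0$
\begin{equation}\label{1.3}
\lim_{T\to+\infty}\frac1T\int_0^T\inf_{Q\in\mathcal K}\|u(t,\gamma(t)+\cdot)-Q\|_{L_2(\Sigma_R)}\,dt=0 .
\end{equation}
\end{theorem}

Thus, outside a set of times of density zero, an observer who moves faster than the linear waves sees either nothing or one solitary wave. If $b<\lambda_1$, one can take $\gamma\equiv0$, and then every solution converges in this sense to the set of stationary solutions.

The next result is a Liouville theorem with no assumption of closeness to a soliton.

\begin{theorem}\label{T1.2}
Let $\Omega$ be generic. Let $u$ be an entire solution and $\gamma$ a fast path such that $\{u(t,\gamma(t)+\cdot):t\in\R\}$ is precompact in $L_2$. Then $u$ is a solitary wave. In particular, there are no breathers with mean speed greater than $c_0$.
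\end{theorem}

Define the speed of the front of a global solution by
$$
v(u)=\inf\bigl\{v>c_0:\ \|u(t)\|_{L_2(x>vt)}\to0\ \text{ as }t\to+\infty\bigr\}.
$$

\begin{theorem}\label{T1.3}
Let $\Omega$ be generic and let $u$ be any global solution. Then $v(u)<+\infty$ and the following assertions hold.

1) If $v(u)>c_0$, there exist $c\ge v(u)$, a nonzero $Q\in\cS_c$ and a fast path $\gamma$ such that for all $R,\eta>0$ the inequality
$$
\|u(t,\gamma(t)+\cdot)-Q\|_{L_2(x>-R)}<\eta
$$
holds on a set of times of positive upper density.

2) If $v>v(u)$ and $e^{\alpha_0x}u_0\in L_2$ for some $\alpha_0>0$, then for certain $\alpha,\delta,C>0$
\begin{equation}\label{1.4}
\|e^{\alpha(x-vt)}u(t)\|\le Ce^{-\delta t}\qquad\forall t\ge0 .
\end{equation}
\end{theorem}

\begin{corollary}\label{C1.1}
Let $\Omega$ be generic, $v>c_0$ and $M_*(v)=\inf\{\|Q\|^2:0\ne Q\in\cS_c,\ c\ge v\}$. Then $0<M_*(v)<+\infty$. If $\|u_0\|^2<M_*(v)$, then $v(u)<v$, so that \eqref{1.4} holds for exponentially weighted data. The number $M_*(v)$ cannot be replaced by a larger one.
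\end{corollary}

For $b<\lambda_1$ and $v=0$ this identifies, for data in $H_0^1$, the exact mass threshold for the decay found in \cite[Theorem~1.3]{F15}.

Finally, a \emph{ground state} of mass $M>0$ is a minimizer for $E_M=\inf\{E(\varphi):\|\varphi\|^2=M\}$. Ground states exist and $E_M<0$, see Section~\ref{S7}. Near them we obtain convergence for all times, with no spectral hypothesis.

\begin{theorem}\label{T1.4}
Let $\Omega$ be generic, $M>0$ and $0<v-c_0\le|E_M|/M$. There is $\delta>0$ with the following property. Let $u_0$ be $\delta$-close in $H^1$ to a ground state of mass $M$, and let $u$ be a global solution with $E(u(t))\le E(u_0)$. Then for some $M_\infty>0$
$$
\lim_{t\to+\infty}\inf\bigl\{\|u(t)-Q\|_{L_2(x>vt)}:\ Q\in\cS_c,\ c>v,\ \|Q\|^2=M_\infty\bigr\}=0 .
$$
\end{theorem}

\begin{remark}\label{R1.1}
The full soliton resolution conjecture is not proved here. For arbitrary data, convergence is local and holds up to a set of times of density zero, and nothing is said about the region $x\le c_0t$. We also do not know whether a prescribed domain, such as a disc or a rectangle, has the properties above.
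\end{remark}

The main new point is that the boundary forces rigidity. A solution localized in $x$ satisfies $\Delta_yu+\cL u+u^2/2=0$, where $\cL=\partial_x^{-1}\partial_t+\partial_x^2+b$, and also $\int_\R u_t\,dx=0$ for every $y$. Suppose that $\partial\Omega$ has an arbitrarily weak singularity of irrational order at some point, and let $g(t,x)$ be the normal derivative of $u$ there. Then all the functions $\cL^jg$ occur as separate coefficients in the expansion of $u$ at this point, and the nonlinearity does not contribute to these coefficients. It follows that the moments of $g$ are polynomials in $t$. A Baire argument transfers this property to all boundary points of a generic smooth domain, and unique continuation carries the information inside.

Several tools are borrowed. The monotonicity estimates follow \cite{MM,CMPS}, and smoothing by exponential weights is in the spirit of \cite{Ka,LM}. Expansions at singular boundary points go back to \cite{Ko}. That a boundary singularity forces radiation is known in linear scattering theory \cite{BPS}. Generic absence of small breathers, under perturbation of the nonlinearity, was proved for Klein--Gordon equations in \cite{GGSZ}. Convergence for most times is a familiar conclusion for extended dissipative systems \cite{GS}.

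Section~\ref{S2} contains the weighted estimates and Section~\ref{S3} the smoothness of localized solutions. The boundary identity is obtained in Section~\ref{S4}. Theorem~\ref{T1.2} is proved in Section~\ref{S5}, Theorems~\ref{T1.1} and~\ref{T1.3} in Section~\ref{S6}, and Theorem~\ref{T1.4} in Section~\ref{S7}.

\section{Weak solutions and weighted estimates}\label{S2}

After the change $x\to x-c_0t$ we may suppose that $b=\lambda_1$ and $c_0=0$. We do so everywhere except in Sections~\ref{S3} and~\ref{S4}. Then
$$
q(u)=3u_x^2+|\nabla_yu|^2-\lambda_1u^2\quad\text{satisfies}\quad\int_\Omega q(u)\,dy\ge0\quad\text{for a.e. }x.
$$
We always take the representative of a solution that is weakly continuous in $H_0^1$. Note that the reflection $(t,x)\to(-t,-x)$ preserves the equation.

\begin{lemma}\label{L2.1}
Let $u$ be a solution, let $\phi(x)$ be smooth and bounded with all its derivatives, and let $\gamma$ be Lipschitz. Then $\int u^2\phi(x-\gamma(t))$ is a Lipschitz function of $t$, and
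\begin{equation}\label{2.1}
\frac d{dt}\int u^2\phi=\int u^2(\phi'''-\gamma'\phi')-\int\Bigl(q(u)-\frac23u^3\Bigr)\phi',
\end{equation}
where $\phi$ and its derivatives are evaluated at $x-\gamma(t)$. In particular, the mass is conserved and $u\in C(I;L_2)$.
\end{lemma}

\begin{proof}
Let $u^h$ be a mollification of $u$ in $x$. All its $x$-derivatives belong to $L_\infty(I;H_0^1)$, and $u^h_t\in L_\infty(I;H^{-1})$. Multiply the mollified equation by $2u^h\phi$ and integrate by parts. The linear terms give those of \eqref{2.1} for $u^h$. Since $u^2\in L_\infty(I;L_2)$, the nonlinear term $\int(u^2)^h(u^h\phi)_x$ tends to $\int u^2(u\phi)_x=\frac23\int u^3\phi'$. It remains to let $h\to0$ in the identity integrated in time.
\end{proof}

\begin{lemma}\label{L2.2}
A sequence of solutions bounded in $L_\infty(I;H^1)$ has a subsequence converging to a solution in $C(I';L_2(\Sigma_R))$ for all compact $I'\subset I$ and all $R$. For each $u_0\in H_0^1$ there is a global solution with $E(u(t))\le E(u_0)$.
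\end{lemma}

\begin{proof}
The time derivatives are bounded in $H^{-2}$, so the first assertion follows from the Rellich and Arzel\`a--Ascoli theorems.

Let $P_n$ be the spectral projection of the Dirichlet operator $-\Delta$ on $[0,n]$. The ordinary differential equation $u_t+\partial_x(bu+\Delta u+P_n(u^2)/2)=0$ in $P_nL_2$, with datum $P_nu_0$, conserves mass and energy. Since $\int|\varphi|^3\le C\|\varphi\|^{3/2}\|\nabla\varphi\|^{3/2}$, its solutions are bounded in $H^1$ uniformly in $n$ and $t$. As above, a subsequence converges to a global solution. The limit conserves mass, so for each $t$ the convergence is strong in $L_2$, and hence in $L_3$. This gives the energy inequality.
\end{proof}

Fix $\beta>0$ and $\alpha\in(0,1]$ with $\alpha^2\le\beta/4$. From now on
$$
\phi(x)=(1+e^{-\alpha x})^{-1},\qquad N(t,s)=\int u^2(t)\,\phi(x-s).
$$
We have $0<\phi'\le e^{-\alpha|x|}$, $|\phi''|\le\alpha\phi'$ and $|\phi'''|\le\alpha^2\phi'$. The function $N$ decreases in $s$. By \eqref{2.1},
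\begin{equation}\label{2.2}
\sup_s|N_t(t,s)|+\int_\R|N_t(t,s)|\,ds\le C .
\end{equation}
In this section $C$ depends only on $\alpha,\beta,\Omega$ and $\sup_t\|u\|_{H^1}$. For $\varepsilon>0$ consider the compact set
$$
Z(t)=\Bigl\{s\in\R:\ \int_s^{s+1}\!\!\int_\Omega u^2(t)\,dydx\ge\varepsilon^2\Bigr\}.
$$
Note that $N(t,s)\ge\varepsilon^2/2$ whenever $s\le s_0\in Z(t)$.

\begin{lemma}\label{L2.3}
There is $\varepsilon=\varepsilon(\beta,\Omega)>0$ such that for every solution and every Lipschitz path with $\gamma'\ge\beta$
\begin{equation}\label{2.3}
\frac d{dt}N(t,\gamma(t))\le-\frac\beta2\int u^2\phi'(x-\gamma(t))+Ce^{-\alpha\dist(\gamma(t),Z(t))}.
\end{equation}
The last term is absent if $Z(t)$ is empty.
\end{lemma}

\begin{proof}
The first integral on the right in \eqref{2.1} does not exceed $-\frac{3\beta}4\int u^2\phi'$. On each cell $B_n=(n,n+1)\times\Omega$, $n\in\mathbb Z$, the weight $\phi'$ varies at most by the factor $e$, and
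\begin{equation}\label{2.4}
\int_{B_n}|u|^3\le\|u\|_{L_2(B_n)}\|u\|^2_{L_4(B_n)}\le C(\Omega)\|u\|_{L_2(B_n)}\int_{B_n}\bigl(q(u)+u^2\bigr).
\end{equation}
So for small $\varepsilon$ the cubic term over the cells with $n\notin Z(t)$ is at most $\int(q(u)+\frac\beta4u^2)\phi'$. On the other cells $\phi'\le Ce^{-\alpha\dist(\gamma(t),Z(t))}$, while $\int|u|^3\le C$.
\end{proof}

Whenever $\beta$ has been chosen, $Z(t)$ is defined with this value of $\varepsilon$.

\begin{lemma}\label{L2.4}
Let $\gamma'\ge2\beta$ and $Z(t)\subset(-\infty,\gamma(t)]$ on $[t_1,t_2]$. Then for $R\ge0$
\begin{equation}\label{2.5}
N(t_2,\gamma(t_2)+R)\le N\bigl(t_1,\gamma(t_1)+R+\beta(t_2-t_1)\bigr)+Ce^{-\alpha R}.
\end{equation}
Suppose that these assumptions hold on $(-\infty,t_0]$, and that there are $t_n\to-\infty$ and $x_n\le\gamma(t_n)$ for which $\{u(t_n,x_n+\cdot)\}$ is precompact in $L_2$. Then
\begin{equation}\label{2.6}
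\int_{x>\gamma(t)}e^{\alpha(x-\gamma(t))/2}u^2(t)\le C\qquad\forall t\le t_0 .
\end{equation}
\end{lemma}

\begin{proof}
To obtain \eqref{2.5}, integrate \eqref{2.3} along the path $\gamma(t)+R+\beta(t_2-t)$. Under the additional assumption, the first term on the right in \eqref{2.5} tends to zero for $t_1=t_n\to-\infty$. Hence the mass in $x>\gamma(t)+R$ is at most $Ce^{-\alpha R}$ for all $R\geq0$, and \eqref{2.6} follows.
\end{proof}

\section{Smoothness of localized solutions}\label{S3}

Let $K\ge\max(1,|b|)$. A solution on $(-2,2)$ is called \emph{$K$-localized} if
$$
\|u(t)\|_{H^1}+\|e^{|x|/K}u(t)\|\le K\qquad\forall t\in(-2,2),
$$
and \emph{localized} if this is true for some $K$. Put $\varkappa=1/(4K)$, $\partial^\mu=\partial_t^{\mu_1}\partial_x^{\mu_2}$ and
$$
\partial_x^{-1}f=-\int_x^{+\infty}f\,dx',\qquad\cL=\partial_x^{-1}\partial_t+\partial_x^2+b .
$$

\begin{lemma}\label{L3.1}
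A $K$-localized solution is smooth in $(t,x)$, and for all $\mu$ and $T<2$
\begin{equation}\label{3.1}
\|\partial^\mu u(t,x,\cdot)\|_{W_4^2(\Omega)}\le Ce^{-\varkappa|x|},\qquad|t|\le T .
\end{equation}
Here $C=C(\mu,T,K,\Omega)$ stays bounded if $\Omega=h_n(\Omega_0)$ and $h_n$ converges in $\mathcal O^3$. Moreover,
\begin{equation}\label{3.2}
\int_\R u_t\,dx=0,\qquad\Delta_yu+\cL u+u^2/2=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $G(t)$ be the evolution operator for $e^{\varkappa x}v$, where $v_t+bv_x+\Delta v_x=0$. After the Fourier transform in $x$ and expansion in $\psi_l$, it is a multiplier of modulus $\exp\{-t\varkappa(3\xi^2+\lambda_l-\varkappa^2-b)\}$. Thus it is the product of $e^{\varkappa t\Delta}$ and a bounded multiplier. The Dirichlet heat kernel is dominated by the free one, so $\|e^{t\Delta}f\|\le Ct^{-3/8}\|f\|_{L_{4/3}}$. Therefore, for $0<t\le4$,
\begin{equation}\label{3.3}
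\|G(t)f\|_{H^1}\le Ct^{-1/2}\|f\|,\qquad\|G(t)f\|_{H^1}\le Ct^{-7/8}\|f\|_{L_{4/3}} .
\end{equation}
The same transforms justify Duhamel's formula below. Every estimate with the weight $e^{\varkappa x}$ has a counterpart with $e^{-\varkappa x}$, obtained by reflection.

We prove by induction on $m$ that
\begin{equation}\label{3.4}
e^{\pm\varkappa x}\partial^\mu u\in L_{\infty,loc}((-2,2);H_0^1),\qquad|\mu|\le m,
\end{equation}
with bounds depending only on $K$, $m$ and the time interval. We have $\|e^{\varkappa|x|}u\|_{L_4}\le\|e^{|x|/K}u\|^{1/4}\|u\|_{L_6}^{3/4}$. So $e^{\varkappa x}uu_x$ is bounded in $L_{4/3}$, and Duhamel's formula with \eqref{3.3} gives the case $m=0$.

For the inductive step we need a linear estimate. Suppose that on an interval $I\subset(-2,2)$
$$
v_t+bv_x+\Delta v_x+(Vv)_x=F,
$$
where $V$, $v$ and $w=e^{\varkappa x}v$ belong to $L_\infty(I;H_0^1)$. Let $\chi(t)$ be the square of a smooth function compactly supported inside $I$. Then
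\begin{gather*}
\|e^{\varkappa x}(Vv)_x\|_{L_{4/3}}\le C\|V\|_{H^1}\|w\|_{H^1},\\
\|\chi'w\|\le C\|\chi w\|_{H^1}^{1/2}\|w\|_{H^{-1}}^{1/2}\le C\bigl(\|\chi w\|_{H^1}+\|w\|_{H^{-1}}\bigr).
\end{gather*}
Duhamel's formula for $\chi w$, estimates \eqref{3.3} and the singular Gronwall inequality yield
\begin{equation}\label{3.5}
\|\chi w\|_{L_\infty(I;H^1)}\le C\bigl(\|w\|_{L_\infty(I;H^{-1})}+\|e^{\varkappa x}F\|_{L_\infty(I;L_{4/3})}\bigr),
\end{equation}
where $C$ depends on $K$, $\chi$ and the norm of $V$.

Assume \eqref{3.4}. Let $|\mu|=m$, let $\delta$ be a difference quotient in $x$ or $t$, let $\tilde u$ be the corresponding shift of $u$, and put $v=\delta\partial^\mu u$. Then $\delta\partial^\mu(u^2/2)=Vv+R$. For $m=0$ we have $V=(u+\tilde u)/2$ and $R=0$. For $m\ge1$ we have $V=\tilde u$, and $R$ is a sum of products of $\delta\partial^\nu u$, $|\nu|\le m-1$, with $\partial^{\nu'}u$ or $\partial^{\nu'}\tilde u$, $|\nu'|\le m$. In both cases $e^{\pm\varkappa x}R_x$ is bounded in $L_{4/3}$ uniformly in the step, locally in time.

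If $\delta$ acts in $x$, then $e^{\pm\varkappa x}v$ is bounded in $L_2$. So \eqref{3.5} proves \eqref{3.4} for $\partial_x\partial^\mu u$. The equation now bounds $e^{\pm\varkappa x}\partial_t\partial^\mu u$ in $H^{-1}$. Hence \eqref{3.5} applies also when $\delta$ acts in $t$. This completes the induction.

By the one-dimensional Sobolev inequality, $\|\partial^\mu u(t,x,\cdot)\|_{H_0^1(\Omega)}\le Ce^{-\varkappa|x|}$. Integrating \eqref{1.1} in $x$, as an identity in $H^{-1}(\Omega)$, we get \eqref{3.2}. By the first identity in \eqref{3.2}, $\partial_x^{-1}u_t$ can be computed from either end of the line. Thus $\|\partial^\mu(\cL u+u^2/2)\|_{L_4(\Omega)}\le Ce^{-\varkappa|x|}$. The $W_4^2$ estimate for the Dirichlet problem in $\Omega$, whose constant is locally uniform in $h\in\mathcal O^3$, gives \eqref{3.1}.
\end{proof}

Recall that $W_4^2(\Omega)\subset C^{1,1/2}(\overline\Omega)$. So the inner normal derivative $\partial_\nu u$ is defined at each point of $\partial\Omega$.

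\section{A boundary identity for generic domains}\label{S4}

\begin{definition}\label{D4.1}
A point $\sigma\in\partial\Omega$ is \emph{rigid} if for every $b$ and every localized solution
\begin{equation}\label{4.1}
\frac{d^{j+1}}{dt^{j+1}}\int_\R x^j\,\partial_\nu u(t,x,\sigma)\,dx=0,\qquad|t|\le1,\quad j=0,1,2,\dots
\end{equation}
The domain is \emph{rigid} if all its boundary points are rigid.
\end{definition}

\begin{theorem}\label{T4.1}
A generic domain is rigid.
\end{theorem}

Rigidity is the only special property of $\Omega$ used in the subsequent sections.

Let $\cE$ be the Fr\'echet algebra of smooth functions $f(t,x)$ on $[-1,1]\times\R$ with finite seminorms $\sup e^{\varkappa|x|}|\partial^\mu f|$. Let $\cE_0$ be the closed subspace defined by $\int_\R f_t\,dx\equiv0$. The operator $\cL:\cE_0\to\cE$ is continuous. By Lemma~\ref{L3.1}, a $K$-localized solution is a $C^1$ function of $y\in\overline\Omega$ with values in $\cE_0$.

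We identify $\R^2$ with $\mathbb C$ and put $D_+=\{\zeta=re^{i\theta}:0<r<r_0,\ 0<\theta<\pi\}$. For $\cE$-valued functions the symbol $O(\cdot)$ refers to each seminorm as $r\to0$.

\begin{lemma}\label{L4.1}
Let $w,f\in C(\overline D_+;\cE)$ satisfy $\Delta_\zeta w=f$ in $D_+$, and let $w=0$ on the diameter. If $f=O(r^{S-2})$ with a non-integer $S>2$, then
$$
w=\sum_{1\le n<S}a_nr^n\sin n\theta+O(r^S),\qquad a_n\in\cE .
$$
\end{lemma}

\begin{proof}
Extend $f$ oddly to the disc and put
$$
w_1(\zeta)=\frac1{2\pi}\int_{|\zeta'|<r_0}\operatorname{Re}\Bigl[\log\Bigl(1-\frac\zeta{\zeta'}\Bigr)+\sum_{1\le n<S}\frac1n\Bigl(\frac\zeta{\zeta'}\Bigr)^n\Bigr]f(\zeta')\,dA(\zeta').
$$
Then $\Delta_\zeta w_1=f$, and $w_1$ vanishes on the diameter. For $|\zeta'|>2r$ the kernel is $O(|\zeta/\zeta'|^{\lceil S\rceil})$, so this region contributes $O(r^S)$. The region $|\zeta'|\le2r$ contributes $O(r^S)$ by scaling. The function $w-w_1$ extends to an odd harmonic function, and it remains to expand its Poisson integral.
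\end{proof}

\begin{lemma}\label{L4.2}
Let $\Omega'$ be a bounded $C^\infty$ domain with $0\in\partial\Omega'$ and inner normal $i$ at $0$. Let $p>3$ be irrational and
$$
H(y)=y+\delta\chi(y)y^{1+p},\qquad-\pi/2<\arg y<3\pi/2 .
$$
Here $\chi$ is smooth, equals $1$ near $0$, and is supported in a disc in which $\overline{\Omega'}$ meets the negative imaginary half-axis only at $0$. If $\delta>0$ is small, then $0$ is a rigid point of $\Omega=H(\Omega')$.
\end{lemma}

\begin{proof}
\emph{Step 1. Conformal coordinates.}
For small $\delta$ the map $H$ is a $C^3$ embedding of $\overline{\Omega'}$. By the Kellogg--Warschawski theorem, the Riemann map of a smooth simply connected domain is smooth up to the boundary, with non-vanishing derivative \cite[Section~3.3]{Po}. Hence for small $r_0$ there is a conformal map $\Psi:D_+\to\Omega'$, smooth on $\overline D_+$, which sends the diameter into $\partial\Omega'$ and satisfies $\Psi(0)=0$, $\Psi'(0)=1$. We may assume that $\chi=1$ on its image. Then $\Phi=H\circ\Psi$ is conformal and
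$$
\Phi'=\Psi'\cdot\bigl(1+\delta(1+p)\zeta^p(\Psi/\zeta)^p\bigr).
$$
Consequently,
\begin{equation}\label{4.2}
J:=|\Phi'|^2=J_0+r^pJ_1+r^{2p}J_2,\qquad J_2\big|_{r=0}=\delta^2(1+p)^2,
\end{equation}
where $J_0,J_1,J_2$ are smooth functions of $(r,\theta)\in[0,r_0]\times[0,\pi]$.

Let $u$ be $K$-localized, $g=\partial_\nu u(\cdot,\cdot,0)$ and $W(\zeta)=u(\cdot,\cdot,\Phi(\zeta))\in\cE_0$. Then $W$ vanishes on the diameter, $W=g\,r\sin\theta+o(r)$, and
\begin{equation}\label{4.3}
\Delta_\zeta W=-J\,(\cL W+W^2/2).
\end{equation}

\emph{Step 2. Asymptotic expansion.}
Consider the locally finite set of exponents
$$
\mathcal I=\{1+n+mp:\ m,n\in\mathbb Z,\ 0\le m\le n\}.
$$
Since $p$ is irrational, an exponent determines $(n,m)$. We claim that for every odd positive integer $S$ and all $\eta\in(0,1)$
\begin{equation}\label{4.4}
W=\sum_{s\in\mathcal I,\ s<S}r^sW_s(\log r,\theta)+O(r^{S-\eta}),
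\end{equation}
where $W_s$ is a polynomial in $\log r$ with coefficients in $C^\infty([0,\pi];\cE)$.

The coefficients of such an expansion are unique. Applying the continuous map $f\mapsto\int_\R f_t\,dx$, which annihilates $W$, we see that \emph{all the coefficients take values in $\cE_0$}. The remainder therefore also takes values in $\cE_0$, and $\cL$ may be applied to \eqref{4.4} term by term.

For $S=1$ the claim is obvious. Assume it for some $S$ and substitute \eqref{4.4} into the right side of \eqref{4.3}. By \eqref{4.2}, the expansion of $J$ consists of powers $r^{n'+m'p}$ with $n'\ge0$ and $0\le m'\le2$. So we obtain terms $r^{s-2}F_s(\log r,\theta)$, $s=1+n+mp$, where
\begin{align}
(n,m)&=(n_1+n'+2,\ m_1+m')&&\text{for the linear term},\label{4.5}\\
(n,m)&=(n_1+n_2+n'+3,\ m_1+m_2+m')&&\text{for the quadratic term},\label{4.6}
\end{align}
and $0\le m_i\le n_i$. In both cases $m\le n$. Thus
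$$
\Delta_\zeta W=\sum_{s\in\mathcal I,\ 3\le s<S+2}r^{s-2}F_s(\log r,\theta)+O(r^{S-\eta}).
$$
With $\ell=\log r$, the problem $\Delta_\zeta(r^sV_s)=r^{s-2}F_s$, $V_s=0$ on the diameter, reads
\begin{equation}\label{4.7}
(\partial_\theta^2+s^2+2s\partial_\ell+\partial_\ell^2)V_s=F_s,\qquad V_s\big|_{\theta=0,\pi}=0 .
\end{equation}
If $s$ is not an integer, the Dirichlet operator $\partial_\theta^2+s^2$ is invertible, while $\partial_\ell$ is nilpotent on polynomials of bounded degree. So \eqref{4.7} has a unique solution polynomial in $\ell$. If $s$ is an integer, the same argument works on the orthogonal complement of $\sin s\theta$. The remaining component is found by integration in $\ell$.

Now apply Lemma~\ref{L4.1}, with exponent $S+2-\eta$, to $W-\sum r^sV_s$. Since all positive integers belong to $\mathcal I$, we get \eqref{4.4} for $S+2$. We also see that $W_1=g\sin\theta$, and that $W_s=V_s$ for non-integer $s$.

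\emph{Step 3. The extreme exponents.}
Let $s_j=1+2j+2jp$, so that $n=m=2j$. In \eqref{4.6} we always have $m<n$. In \eqref{4.5} the equality $m=n$ requires $n'=0$, $m'=2$ and $m_1=n_1$. Therefore
$$
F_{s_j}=-\delta^2(1+p)^2\cL W_{s_{j-1}},\qquad j\ge1 .
$$
For $j\geq1$ the number $s_j$ is irrational. By \eqref{4.7} and induction, $W_{s_j}=f_j\sin\theta$, where
$$
f_0=g,\qquad(s_j^2-1)f_j=-\delta^2(1+p)^2\cL f_{j-1}.
$$
All $f_j$ belong to $\cE_0$. Hence $\cL^jg$ is well defined and belongs to $\cE_0$ for every $j$.

\emph{Step 4. Moments.}
Let $\mu_j(f)=\int_\R x^jf\,dx$. For $f\in\cE_0$, integration by parts gives
$$
\mu_j(\cL f)=-\frac1{j+1}\partial_t\mu_{j+1}(f)+j(j-1)\mu_{j-2}(f)+b\mu_j(f).
$$
We show by induction on $j$ that $\partial_t^{j+1}\mu_j(\cL^ig)=0$ for all $i$. For $j=0$ this says that $\cL^ig\in\cE_0$. For the step from $j$ to $j+1$, apply $\partial_t^{j+1}$ to the last identity with $f=\cL^ig$. The case $i=0$ is \eqref{4.1}.
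\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4.1}]
Let $\sigma\in\partial\Omega_0$, $j\ge0$ and $K\in\mathbb N$. Let $\mathcal F(\sigma,j,K)$ be the set of $h\in\mathcal O^3$ with the following property: for some $|b|\le K$ there is a $K$-localized solution on $\R\times h(\Omega_0)$ for which the left side of \eqref{4.1}, taken at the point $h(\sigma)$, has modulus at least $1/K$ for some $|t|\le1$.

This set is closed in $\mathcal O^3$. Indeed, let $h_n\to h$, and let $b_n,u_n$ be the corresponding constants and solutions. We use Lemma~\ref{L3.1} and the Arzel\`a--Ascoli theorem. Along a subsequence $b_n\to b$, and all the functions $\partial^\mu u_n(t,x,h_n(\cdot))$ converge in $C^1(\overline\Omega_0)$, locally uniformly in $(t,x)$. Transported by $h$, the limit satisfies \eqref{1.1} and vanishes on the boundary. It is $K$-localized by Fatou's lemma. By \eqref{3.1}, the left sides of \eqref{4.1} converge uniformly for $|t|\le1$. So $h\in\mathcal F(\sigma,j,K)$.

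Next, the complement of $\mathcal F(\sigma,j,K)$ is dense in $\mathcal O^k$. Any nonempty open subset of $\mathcal O^k$ contains a set $\{h\in\mathcal O^k:\|h-h'\|_{C^m}<\eta\}$, where $h'$ is a $C^\infty$ embedding, $m$ is finite and $3\le m\le k$. Choose Cartesian coordinates centered at $h'(\sigma)$ and apply Lemma~\ref{L4.2} to $\Omega'=h'(\Omega_0)$, with an irrational $p>m$. For small $\delta$ we have $\|H\circ h'-h'\|_{C^m}<\eta$ and $H\circ h'\notin\mathcal F(\sigma,j,K)$. By closedness, all smooth maps sufficiently close to $H\circ h'$ in $C^m$ have the same two properties.

Remove from $\mathcal O^k$ the sets $\mathcal F(\sigma,j,K)$ for all $j$, $K$ and all $\sigma$ in a countable dense subset of $\partial\Omega_0$. By Baire's theorem a dense $G_\delta$ set remains. For $h$ in this set, \eqref{4.1} holds at a dense set of boundary points. By continuity it holds at all of them.
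\end{proof}

\section{Rigidity of localized solutions}\label{S5}

\begin{lemma}\label{L5.1}
Let $u$ be a localized solution, $c\in\R$ and $z=u_t+cu_x$. If $\partial_\nu z=0$ on $\partial\Omega$ for all $x$ and $|t|\le1$, then $z=0$ for $|t|\le1/2$.
\end{lemma}

\begin{proof}
Place the origin of the $y$-plane so that $|y|\ge1$ in $\Omega$, and let $\varphi=|y|^2/2$. We first check the Carleman estimate
\begin{equation}\label{5.1}
2\tau^{3/2}\|e^{\tau\varphi}w\|_{L_2(\Omega)}\le\|e^{\tau\varphi}(\Delta_y+\ell)w\|_{L_2(\Omega)},\qquad w\in H_0^2(\Omega),\ \tau>0,\ \ell\in\mathbb C .
\end{equation}
It suffices to take $w\in C_0^\infty(\Omega)$. For $f=e^{\tau\varphi}w$ the function on the right is $Sf+Af$, where
$$
S=\Delta_y+\tau^2|y|^2+\operatorname{Re}\ell,\qquad A=-2\tau(y\cdot\nabla_y+1)+i\operatorname{Im}\ell .
$$
The operator $S$ is symmetric and $A$ is antisymmetric. So the squared norm of $Sf+Af$ is at least $([S,A]f,f)$. Since $[S,A]=-4\tau\Delta_y+4\tau^3|y|^2$, we get \eqref{5.1}.

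Let $\|f\|_*=\|e^{\varkappa x/2+\tau\varphi}f\|_{L_2(\R^2\times\Omega)}$. After conjugation by $e^{\varkappa x/2}$, the operators $\cL$ and $\partial_x^{-1}$ are Fourier multipliers in $(t,x)$, and the second one is bounded by $2/\varkappa$. By \eqref{3.2}, $\Delta_yz+\cL z+uz=0$. By \eqref{3.1} and the hypothesis, $u$ is bounded and $z(t,x,\cdot)\in H_0^2(\Omega)$ for $|t|\le1$.

Fix $|t_0|\le1/2$. Take a smooth $\chi(t)$, $0\le\chi\le1$, supported in $|t-t_0|<1/2$ and equal to $1$ for $|t-t_0|\le1/4$. Put
$$
\vartheta(t)=\chi(t)e^{-\tau\Lambda(t-t_0)^2},\qquad\Lambda=16\max_{\overline\Omega}\varphi .
$$
Then
$$
(\Delta_y+\cL)(\vartheta z)=-u\vartheta z+\vartheta'\partial_x^{-1}z,\qquad|\vartheta'|\le\tau\Lambda\vartheta+|\chi'|e^{-\tau\Lambda/16}.
$$
Applying \eqref{5.1} at each frequency, we obtain
$$
\tau^{3/2}\|\vartheta z\|_*\le C(1+\tau)\|\vartheta z\|_*+C,
$$
with $C$ independent of $\tau$. Hence $\|\vartheta z\|_*\to0$ as $\tau\to+\infty$. Since $\vartheta e^{\tau\varphi}\ge1$ in a fixed neighborhood of $t_0$, the function $z$ vanishes there.
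\end{proof}

\begin{theorem}\label{T5.1}
Let $\Omega$ be rigid and let $u$ be an entire solution. Suppose that for each $n\in\mathbb Z$ the function $u(n+\cdot,x_n+\cdot)$ is $K_n$-localized. Suppose also that along a sequence $\mathcal N$ of integers tending to $+\infty$ the numbers $K_n$ are bounded and $x_n/n\to c$. Then $u=Q(x-ct,y)$ with $Q\in\cS_c$.
\end{theorem}

\begin{proof}
Fix $\sigma\in\partial\Omega$. Let $g(t,x)=\partial_\nu u(t,x,\sigma)$ and $\mu_j(t)=\int_\R x^jg\,dx$. By \eqref{4.1} on each interval $[n-1,n+1]$, every $\mu_j$ is a polynomial on $\R$. By \eqref{3.1}, for every $j$
\begin{equation}\label{5.2}
\sup_{n\in\mathcal N}\int_\R|x-x_n|^j|g(n,x)|\,dx<+\infty .
\end{equation}
The function $g(t,\cdot)$ decays exponentially, so it is determined by its moments.

Assume that $g\not\equiv0$, and let $\mu_m$ be the first moment that does not vanish identically. Then
\begin{gather*}
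\int_\R(x-x_n)^mg(n,x)\,dx=\mu_m(n),\\
\int_\R(x-x_n)^{m+1}g(n,x)\,dx=\mu_{m+1}(n)-(m+1)x_n\mu_m(n).
\end{gather*}
By \eqref{5.2} the polynomial $\mu_m$ is bounded on $\mathcal N$, so it is a nonzero constant. The second identity then shows that on $\mathcal N$ the sequence $x_n$ differs from a polynomial in $n$ by $O(1)$. Since $x_n/n\to c$, we get $x_n=cn+O(1)$ on $\mathcal N$. Therefore each polynomial $\int_\R(x-ct)^jg(t,x)\,dx$ is bounded on $\mathcal N$, and hence constant. Thus $g(t,ct+\cdot)$ does not depend on $t$.

We have shown that $\partial_\nu(u_t+cu_x)=0$ at every boundary point. By Lemma~\ref{L5.1}, $u_t+cu_x\equiv0$. Now \eqref{3.2} gives $Q=u(0)\in\cS_c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.2}]
Choose $\beta$ with $0<2\beta\le\gamma'$. By precompactness, $Z(t)\subset[\gamma(t)-d,\gamma(t)+d]$ for some $d\geq0$ and all $t$. Apply \eqref{2.6} with the path $\gamma+d$, and argue in the same way for the reflected solution. We obtain
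$$
\sup_t\|e^{\alpha|x-\gamma(t)|/4}u(t)\|<+\infty .
$$
So Theorem~\ref{T5.1} applies with $x_n=\gamma(n)$ and constant $K_n$.
\end{proof}

\section{Large-time behavior of solutions}\label{S6}

In this section $\Omega$ is rigid. Consider pairs $\omega=(U,\Gamma)$ consisting of a function and a path. We give them the metrizable topology of convergence of $U$ in $C([-R,R];L_2(\Sigma_R))$ and of $\Gamma$ in $C[-R,R]$, for every $R$. The maps
$$
\cT_s(U,\Gamma)=\bigl(U(s+\cdot,\Gamma(s)+\cdot),\ \Gamma(s+\cdot)-\Gamma(s)\bigr)
$$
are continuous and satisfy $\cT_s\cT_{s'}=\cT_{s+s'}$. For $A>0$ and $0<c_1\le c_2$, let $\mathcal X$ be the set of pairs in which $U$ is an entire solution, $\sup_t\|U\|_{H^1}\le A$, $\Gamma(0)=0$ and $c_1\le\Gamma'\le c_2$. By Lemma~\ref{L2.2} this set is compact, and $\cT_s$ is a flow on it.

\begin{lemma}\label{L6.1}
Let $P$ be an invariant Borel probability measure on $\mathcal X$. Then for $P$-almost every $(U,\Gamma)$ the limit $c=\lim_{t\to+\infty}\Gamma(t)/t$ exists, and $U=Q(x-ct,y)$ with $Q\in\cS_c$. Moreover, $\int c\,dP=\int\Gamma(1)\,dP$.
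\end{lemma}

\begin{proof}
The assertions about $c$ follow from Birkhoff's theorem for the function $\Gamma(1)$. We show next that almost every $U$ is localized.

Let $\beta=c_1/4$, and let $N$ and $Z$ refer to $U$. The mass $\|U(0)\|^2$ is an invariant Borel function on $\mathcal X$. The case $U=0$ is trivial. So it suffices to consider the invariant set $\{\|U(0)\|^2>m\}$ for an arbitrary $m\in(0,\varepsilon^2/2]$. Let $\Theta$ be smooth and non-decreasing, equal to $0$ on $(-\infty,m/2]$ and to $1$ on $[m,+\infty)$. Put
$$
a(t)=\int_\R\bigl(\Theta(N(t,s))-\mathbf 1_{\{s<0\}}\bigr)\,ds .
$$
This number is finite, since $N(t,-\infty)>m$ and $N(t,+\infty)=0$. By \eqref{2.2}, $a$ is Lipschitz, with a constant independent of $\omega$. If $s_0\in Z(t)$, then $\Theta(N(t,s))=1$ for $s\le s_0$. Therefore $Z(t)\subset(-\infty,a(t)]$.

The Borel function $f(\omega)=a(0)$ satisfies $f(\cT_t\omega)=a(t)-\Gamma(t)$. So $f\circ\cT_{-1}-f$ is bounded, and by Birkhoff's theorem $f(\cT_{-n}\omega)/n$ converges almost everywhere. By invariance it converges to zero in measure, so the limit is zero. Thus, almost surely, $a(t)=\Gamma(t)+o(|t|)$ as $t\to-\infty$. Since $\Gamma(t)\le4\beta t$ for $t\le0$, there is $d=d(\omega)\ge0$ such that
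$$
Z(t)\subset(-\infty,d+2\beta t]\qquad\forall t\le2 .
$$
By Poincar\'e's recurrence theorem, almost surely $\cT_{t_n}\omega\to\omega$ for some $t_n\to-\infty$. Then $U(t_n,\Gamma(t_n)+\cdot)\to U(0)$ weakly in $L_2$. The norms are equal, so the convergence is strong. Now \eqref{2.6}, with the path $d+2\beta t$, shows that $e^{\alpha x/4}U(t)$ is bounded in $L_2$ for $|t|\le2$.

The map $(U,\Gamma)\mapsto(U(-t,-x),-\Gamma(-t))$ preserves $\mathcal X$ and takes $P$ to an invariant measure. So almost surely the same bound holds with the weight $e^{-\alpha x/4}$. Hence almost every $U$ is localized.

Let $K(\omega)$ be the least integer $K$ for which $U$ is $K$-localized. By invariance, almost surely $K(\cT_n\omega)<+\infty$ for all $n\in\mathbb Z$. By recurrence, almost surely $K(\cT_n\omega)=K(\omega)$ for infinitely many $n>0$. It remains to apply Theorem~\ref{T5.1} with $x_n=\Gamma(n)$.
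\end{proof}

Now let $u$ be a global solution, $A=\sup_t\|u\|_{H^1}$ and $0<c_1\le\gamma'\le c_2$. For $t<0$ extend $u$ by $u_0$ and $\gamma$ linearly. As in Lemma~\ref{L2.2}, the orbit $\{\cT_s(u,\gamma):s\ge0\}$ is precompact, and its limit points as $s\to+\infty$ belong to $\mathcal X$. By the Krylov--Bogolyubov argument, every sequence $T_n\to+\infty$ has a subsequence along which
\begin{equation}\label{6.1}
\frac1{T_n}\int_0^{T_n}\delta_{\cT_s(u,\gamma)}\,ds\rightharpoonup P .
\end{equation}
Here $P$ is an invariant probability measure supported on these limit points.

\begin{proof}[Proof of Theorem~\ref{T1.1}]
The function $\omega\mapsto\inf_{Q\in\mathcal K}\|U(0)-Q\|_{L_2(\Sigma_R)}$ is continuous on the closure of the orbit. By Lemma~\ref{L6.1} it vanishes almost everywhere for every limit measure in \eqref{6.1}. This is \eqref{1.3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.3}]
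We first construct a path that follows the front. Let $\beta>0$ and $r(t)=\sup Z(t)$, with $\sup\emptyset=-\infty$. This function is locally bounded above, because $u\in C([0,+\infty);L_2)$. Put
$$
\gamma_0(t)=2\beta t+\max\Bigl\{0,\ \sup_{0\le s\le t}\bigl(r(s)-2\beta s\bigr)\Bigr\}.
$$
For $s\in[0,t]$ the line $s\mapsto\gamma_0(t)-2\beta(t-s)$ lies to the right of $Z(s)$, and it is non-negative at $s=0$. By \eqref{2.5},
\begin{equation}\label{6.2}
N(t,\gamma_0(t)+R)\le N(0,R)+Ce^{-\alpha R}\qquad\forall t,R\ge0 .
\end{equation}
Choose $R_0$ for which the right side is at most $\varepsilon^2/4$. By \eqref{2.2} there is $\tau>0$, independent of $t$, such that $N(s,\gamma_0(t)+R_0)<\varepsilon^2/2$ for $s\in[t,t+\tau]$. For these $s$ we have $r(s)\le\gamma_0(t)+R_0$. It follows that $2\beta\le\gamma_0(t+1)-\gamma_0(t)\le c_2$ for some constant $c_2$. So the path
$$
\gamma(t)=\int_t^{t+1}\gamma_0(s)\,ds
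$$
satisfies $2\beta\le\gamma'\le c_2$ and $0\le\gamma-\gamma_0\le c_2$. By \eqref{6.2},
$$
v(u)\le\bar v:=\limsup_{t\to+\infty}\gamma(t)/t<+\infty .
$$

1) Let $v(u)>0$ and take $\beta=v(u)/4$. Choose $T_n$ in \eqref{6.1} so that $\gamma(T_n)/T_n\to\bar v$. Then $\int c\,dP=\int\Gamma(1)\,dP=\bar v$. By Lemma~\ref{L6.1}, the support of $P$ contains a point $\omega=(U,\Gamma)$ with $U=Q(x-ct,y)$ and $c=\lim\Gamma(t)/t\ge\bar v\ge v(u)$.

We check that $Q\ne0$. Write $\omega=\lim\cT_{t_n}(u,\gamma)$, where $t_n\to+\infty$. Since $c>2\beta$, we have $\Gamma(s+1)-\Gamma(s)>2\beta$ for some $s$. So for large $n$ the function $\gamma_0(t)-2\beta t$ is not constant on $[t_n+s,t_n+s+2]$. By the definition of $\gamma_0$, this interval contains a time $s_n$ with
$$
\gamma_0(t_n+s)\le r(s_n)\le\gamma_0(t_n+s+2).
$$
Thus $s_n-t_n$ and $r(s_n)-\gamma(t_n)$ are bounded, while $r(s_n)\in Z(s_n)$. Passing to the limit gives $U\ne0$.

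Every open neighborhood of $\omega$ has positive measure. By \eqref{6.1}, the orbit visits it for a set of times of positive upper density. This proves assertion 1) with the norm of $L_2(\Sigma_R)$, for every $R$. By \eqref{6.2}, the mass of $u(t)$ in $x>\gamma(t)+R$ tends to zero as $R\to+\infty$, uniformly in $t$. So the assertion holds on half-lines as well.

2) Take $v'\in(v(u),v)$, $\beta=v'/2$ and $\alpha\le2\alpha_0$. Since $\|u(t)\|_{L_2(x>v't)}\to0$, there is $d\ge0$ such that $Z(t)\subset(-\infty,d+v't]$ for all $t\ge0$. We have $N(0,R)\le Ce^{-\alpha R}$, so \eqref{2.5} gives $N(t,d+v't+R)\le Ce^{-\alpha R}$. Hence $\|e^{\alpha(x-v't)/4}u(t)\|\le C$. This implies \eqref{1.4} with $\alpha/4$ in place of $\alpha$ and $\delta=\alpha(v-v')/4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1.1}]
Suppose that $v(u)\ge v$. The profile $Q$ from Theorem~\ref{T1.3} has speed $c\ge v$ and is a weak limit of translates of $u(t)$. So $\|u_0\|^2\ge\|Q\|^2\ge M_*(v)$.

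Now take $\beta=v$. If $Q\in\cS_c$, $c\ge v$ and $\|Q\|<\varepsilon$, then \eqref{2.3} along the path $ct$ gives $Q=0$. Hence $M_*(v)\ge\varepsilon^2$. By \eqref{7.1} below, ground states of large mass have arbitrarily large speed, so $M_*(v)<+\infty$. Finally, a nonzero solitary wave with $c\ge v$ decays exponentially in $x$ by \eqref{2.6}, and it violates \eqref{1.4}. So the threshold is exact.
\end{proof}

\section{Solutions close to ground states}\label{S7}

We begin with the concentration-compactness argument of Cazenave and Lions \cite{CL}. By the Gagliardo--Nirenberg inequality, $E_M>-\infty$ and minimizing sequences are bounded in $H^1$. The functions $\sqrt s\,f(sx)\psi_1(y)$, with $f,\psi_1>0$ and $s\to0$, show that $E_M<0$. The quadratic part of $E$ is non-negative, so $E(\sqrt\theta\varphi)\le\theta^{3/2}E(\varphi)$ for $\theta\ge1$. Hence $E_{\theta M}\le\theta^{3/2}E_M$, and therefore $E_M<E_{M'}+E_{M-M'}$ for $0<M'<M$.

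Let $\|\varphi_n\|^2\to M$ and $E(\varphi_n)\to E_M$. Then $\int\varphi_n^3$ is bounded away from zero for large $n$. By \eqref{2.4}, after translations a subsequence has a nonzero weak limit. The Brezis--Lieb lemma and the strict inequality above force its mass to be $M$. The convergence is then strong in $L_2$ and $L_3$, and hence in $H^1$.

Thus the set of ground states of mass $M$ is nonempty and compact in $H^1$ modulo translations. It is also stable: if $\delta$ is small, a solution as in Theorem~\ref{T1.4} stays for all $t\ge0$ in a prescribed $H^1$-neighborhood of this set. By the Euler--Lagrange equation, each ground state $Q$ belongs to some $\cS_c$, and
\begin{equation}\label{7.1}
cM=-3E_M+\frac12\int\bigl(|\nabla Q|^2-\lambda_1Q^2\bigr)\ge3|E_M| .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T1.4}]
Take $\beta=v$. By \eqref{7.1}, the ground states of mass $M$ have speeds at least $3\beta$. Define $\gamma(t)$ by $N(t,\gamma(t))=\|u_0\|^2/2$. Since $N_s<0$, it follows from \eqref{2.2} that $\gamma$ is locally Lipschitz. By \eqref{2.1},
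$$
\gamma'=\frac{\int u^2\phi'''-\int\bigl(q(u)-\frac23u^3\bigr)\phi'}{\int u^2\phi'},
$$
where the weights are evaluated at $x-\gamma(t)$. The right side is a functional of $u(t)$ which is continuous on $H_0^1\setminus\{0\}$ and invariant under translations. It equals $c$ on $\cS_c\setminus\{0\}$, as one sees by applying the formula to a solitary wave. By compactness and stability, for small $\delta$ there are $c_2$ and $d$ such that
$$
2\beta\le\gamma'\le c_2,\qquad Z(t)\subset[\gamma(t)-d,\gamma(t)+d]\qquad\forall t\ge0 .
$$
By \eqref{2.5}, for $R\geq0$ and $t\to+\infty$,
\begin{equation}\label{7.2}
N(t,\gamma(t)+d+R)\le o(1)+Ce^{-\alpha R}.
\end{equation}

The distance from any line $s_0+\beta t$ to $Z(t)$ eventually grows linearly. By \eqref{2.3}, $N(t,s_0+\beta t)$ has a limit, and $\int u^2\phi'(x-s_0-\beta t)$ is integrable over $t>0$. The latter function is Lipschitz by Lemma~\ref{L2.1}, so it tends to zero. Since $|\phi(x-s_0)-\mathbf 1_{\{x>0\}}|\le C(s_0)\phi'(x)$, the limit does not depend on $s_0$ and equals
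$$
M_\infty=\lim_{t\to+\infty}\|u(t)\|^2_{L_2(x>\beta t)}\ge\|u_0\|^2/2 .
$$
Integrate \eqref{2.3} from $t$ to $+\infty$ along the line of slope $\beta$ that passes through $\gamma(t)-d-R$ at time $t$. This gives $M_\infty\le N(t,\gamma(t)-d-R)+Ce^{-\alpha R}$. Hence
$$
\int u^2(t)\bigl[\phi(x-\beta t)-\phi(x-\gamma(t)+d+R)\bigr]\le o(1)+Ce^{-\alpha R}.
$$
For large $t$ the bracket is non-negative, and it is at least $1/4$ for $\beta t<x<\gamma(t)-d-R$. Together with \eqref{7.2} we obtain
\begin{equation}\label{7.3}
\limsup_{t\to+\infty}\int_{x>\beta t,\ |x-\gamma(t)|>R}u^2(t)\le Ce^{-\alpha R}\qquad\forall R\ge0 .
\end{equation}

Let $t_n\to+\infty$. Along a subsequence, $\cT_{t_n}(u,\gamma)\to(U,\Gamma)\in\mathcal X$. By \eqref{7.3}, the mass of $U(t)$ in $|x-\Gamma(t)|>R$ is at most $Ce^{-\alpha R}$ for all $t$ and $R$. By Theorem~\ref{T5.1}, $U=Q(x-ct,y)$ with $Q\in\cS_c$ and $c\ge2\beta$. Using \eqref{7.3} once more, we get
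$$
\|u(t_n)-Q(\cdot-\gamma(t_n))\|_{L_2(x>\beta t_n)}\to0,\qquad\|Q\|^2=M_\infty .
$$
Since the sequence $t_n$ was arbitrary, the theorem follows.
\end{proof}

\end{document}
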